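\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\K{\mathcal K}\def\O{\mathcal O}\def\m{\mathfrak m}\def\fa{\mathfrak a}
\def\Q{\mathbb Q}\def\Z{\mathbb Z}\def\F{\mathbb F}\def\PP{\mathbb P}\def\V{\mathbb V}
\def\ii{\mathbf i}\def\cG{\mathcal G}
\DeclareMathOperator{\Jac}{Jac}\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}\DeclareMathOperator{\Lie}{Lie}\DeclareMathOperator{\vol}{vol}
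\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\Fr}{Fr}\DeclareMathOperator{\sw}{sw}
\DeclareMathOperator{\eu}{eu}\DeclareMathOperator{\coker}{coker}\DeclareMathOperator{\Gal}{Gal}

\begin{document}
\title{Arithmetic local constants and root numbers of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Dokchitser, Green, Konstantinou and Morgan wrote the parity of the rank of a Jacobian as a product of arithmetic local constants. Assuming the Shafarevich--Tate conjecture, we determine these constants one place at a time. For every curve over every local field of characteristic $0$, the arithmetic constant is the local root number times the invariant of an explicit Brauer class. The prime $2$ contributes a Stiefel--Whitney class built from ramification points. The contribution of odd primes comes from an unconditional formula, valid for all isogenies of principally polarised abelian varieties and all reduction types.
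\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

There are two ways of attaching a sign to a curve $Y$ over a local field $\K$. One is the root number $w(Y/\K)$ of Langlands and Deligne. The other is the constant $w_{\rm arith}(Y/\K)$, which Dokchitser, Green, Konstantinou and Morgan \cite{DGKM} construct from a map $Y\to\PP^1$, using Tamagawa numbers, periods and deficiencies of auxiliary curves. Their main theorem says that over a number field $K$, under the Shafarevich--Tate conjecture,
$$(-1)^{\rk\Jac_Y}=\prod_v w_{\rm arith}(Y/K_v).$$
They leave open how the two local signs are related. The purpose of this paper is to give the exact relation.

\begin{theorem}[=Theorem \ref{main}]\label{intromain}
To a cover $Y\to\PP^1$ over a field $L$ of characteristic $0$ one can attach an explicit class $\mathfrak b(Y)\in\Br(L)[2]$, compatibly with extension of $L$. If the Shafarevich--Tate conjecture holds, then over every local field $\K$ of characteristic $0$,
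$$w_{\rm arith}(Y/\K)=w(Y/\K)\cdot\mathfrak b(Y/\K).$$
\end{theorem}

Here $\Br(\K)[2]$ is viewed inside $\{\pm1\}$, and $w_{\rm arith}$ is formed with the Brauer relations constructed in \cite[proof of Theorem 7.3]{DGKM}. There is no restriction on the genus, the reduction type or the residue characteristic. Over a number field the factors $\mathfrak b(Y/K_v)$ multiply to $1$, so the theorem is a place-by-place refinement of the parity conjecture. It also computes local root numbers, including wildly ramified ones, from arithmetic data.

\begin{remark}
By the Shafarevich--Tate conjecture we mean the finiteness of the Tate--Shafarevich group of every abelian variety over every number field. According to \cite[\S1]{Ge}, this has recently been proved by OpenAI. We have not checked that proof, and we display the hypothesis wherever it is used.
\end{remark}

The constant $w_{\rm arith}$ is a product of signs $(-1)^{\ord_p\Lambda_\Theta(X/\K)}$, where $\Theta$ is a Brauer relation in a group of automorphisms of a curve $X$. Each sign comes from an isogeny. For odd $p$ we treat all isogenies, and assume no conjecture.

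\begin{theorem}[=Theorem \ref{odd}]\label{introodd}
Let $f:A\to B$ be an isogeny of principally polarised abelian varieties over a local field $\K$ of characteristic $0$, and let $p$ be an odd prime. Then
$$(-1)^{\ord_p\frac{\#\coker f(\K)}{\#\ker f(\K)}}=w_p(f)\cdot\det(\ker f)(-1).$$
\end{theorem}

The term $w_p(f)$ is a product of root numbers of eigenspaces of $f^\dagger f$ (Definition \ref{wp}). It equals $w(A/\K)$ when $f^\dagger f=p$.

For $p=2$ the relations come from $C_2\times C_2$ and the dihedral group $D_8$ of order $8$, and the correction has a different nature.

\begin{theorem}[see Theorem \ref{two}]\label{introtwo}
Assume the Shafarevich--Tate conjecture. Let $X\to C$ be a $C_2\times C_2$- or $D_8$-cover of curves over a local field $\K$ of characteristic $0$, and let $\Theta$ be the relation of Definition \ref{rho}. Then
$$(-1)^{\ord_2\Lambda_\Theta(X/\K)}=w(X^{\tau_{\Theta,2}}/\K)\cdot\sw_2(\rho),$$
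where $\rho$ is an explicit virtual orthogonal Artin representation, read off from the ramification points and the geometric components of $X$.
\end{theorem}

For the simplest covers this takes the following form.

\begin{corollary}[proved in \S\ref{scomp}]\label{hyp}
Assume the Shafarevich--Tate conjecture. Let $h\in\K[x]$ be monic, non-constant and separable, with $h(0)\ne0$, and put $F=\K[\theta]/(h(\theta))$. Let $J_1,J_2,J$ be the Jacobians of $y^2=h(x)$, $y^2=xh(x)$, $y^2=h(x^2)$, and let $f:J_1\times J_2\to J$ be given by pull-back. Then
$$w(J_1/\K)\,w(J_2/\K)=(-1)^{\ord_2\frac{\#\coker f(\K)}{\#\ker f(\K)}}\prod_{i<j}(a_i,a_j),$$
where $\langle a_1,a_2,\dots\rangle$ is a diagonalisation of the quadratic form $\Tr_{F/\K}(u^2-\theta v^2)$ on $F^2$.
\end{corollary}

\begin{example}
Take $h=x^2+ax+b$ with $a\neq0$, and let $D=a^2-4b$. The form is $\langle2,2D,a,abD\rangle$. As $(D,b)=1$, the product of Hilbert symbols is $(a,-b)(-2a,D)$. This is the correction term in the $2$-isogeny formula of \cite{DD2}. For $h=x^3+ax^2+bx+c$ of discriminant $D$, with $b$ and $l=ab-9c$ non-zero, one gets $(b,-c)(-2l,D)(l,-b)$. This is the term found by Green and Maistret \cite{GM}.
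\end{example}

The main difficulty in Theorem \ref{introodd} is wild ramification in residue characteristic $p$. We climb the cyclotomic tower until $A$ agrees, to high order, with an isotrivial abelian variety in characteristic $p$, and then use the Birch--Swinnerton-Dyer formula over a function field. For Theorem \ref{introtwo} we show that the discrepancy does not change when branch points collide, nor when the cover moves in a linear system. These two moves connect any cover to a trivial case.

\begin{remark}
The closest earlier results are as follows.
\begin{enumerate}
\item Theorem \ref{introodd} was proved by Coates, Fukaya, Kato and Sujatha \cite{CFKS} when $f^\dagger f=p$, with restrictions on the reduction above $p$. \v Cesnavi\v cius \cite{Ce} removed these for elliptic curves. Morgan \cite{Mo} treats general $f$ when $A$ is semistable, with good ordinary reduction above $p$.
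\item At $2$, local identities are known for elliptic curves \cite{KrT,DD2,GM} and for Richelot isogenies of semistable genus $2$ curves \cite{DM,Ge}. The appendix to \cite{GM} conjectures a correction term for certain hyperelliptic curves. Gehrunger \cite{Ge} interprets the genus $2$ identity through a Brauer class. He also reports announced results on $L$-functions that would imply the global parity conjecture. For us the global statement is an intermediate step.
\end{enumerate}
The idea of deducing a local identity from a global one by approximation is taken from \cite{DD2}.
\end{remark}

\subsection{Overview of the paper}
In \S\ref{siso} we attach root numbers to isogenies, and in \S\ref{sodd} we prove Theorem \ref{introodd}. In \S\ref{spar} we deduce the global parity statement needed at the prime $2$. Theorem \ref{introtwo} occupies \S\S\ref{stwo}--\ref{slin}. In \S\ref{scomp} we prove Theorem \ref{intromain} and Corollary \ref{hyp}, and say what remains open.

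\subsection{Notation}
Local fields $\K$ have characteristic $0$ unless stated otherwise, and $\Gamma=\Gal(\bar\K/\K)$. Characters of $\Gamma$ are also viewed as characters of $\K^\times$. We write $\chi_a$ for the character of $\K(\sqrt a)$, $(a,b)$ for the Hilbert symbol and $\sw_2$ for the second Stiefel--Whitney class. Curves are smooth and proper, but possibly disconnected. The symbols $\Lambda_\Theta$, $f_\Phi$, $\tau_{\Theta,p}$ and $w(X^\tau)$ are those of \cite{DGKM}.

Once a prime $p$ is fixed, we put $z(f)=\ord_p(\#\coker f/\#\ker f)$ for a homomorphism $f$ with finite kernel and cokernel. For an isogeny this refers to $\K$-points. When the map is understood we write $z(M)$, with $M$ the group on which it is induced. The function $z$ is additive in exact sequences. For a finite Galois module $M$, the character $\det M$ with values in $\F_p^\times$ is the product of the determinants of the composition factors of $M[p^\infty]$.

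Root numbers are taken with respect to an additive character $\psi$. We use the following facts.
\begin{enumerate}
\item[(W1)] $w$ is multiplicative in direct sums, $w(1)=1$, $w(V)w(V^*)=\det V(-1)$, and $w(\Ind V)=w(V)w(\Ind1)^{\dim V}$ \cite{De1}.
\item[(W2)] For a virtual orthogonal Artin representation, $w(\rho)=w(\det\rho)\sw_2(\rho)$ \cite{De2}. Hence $w(\chi_a)w(\chi_b)=(a,b)w(\chi_{ab})$, and $w(\chi_a\rho)=w(\rho)\det\rho(a)$ if $\dim\rho=0$. The global root number of such a representation is $1$ \cite{FQ}.
\item[(W3)] For such $\rho$ and non-archimedean $\K$, $w(\rho\otimes Sp(2))=\det\rho(-1)\,(-1)^{\dim\rho^\Gamma}$ \cite{Sa}.
\item[(W4)] Let $F/\K$ be an \'etale algebra of discriminant $D$, let $\beta\in F^\times$, and suppose $\Tr(\beta y^2)\simeq\langle a_1,\dots,a_n\rangle$. Then $w(\Ind_{F/\K}\chi_\beta)=(2,D)\prod w(\chi_{a_i})$. This is \cite[Th\'eor\`eme $1'$]{Se} combined with (W2).
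\end{enumerate}

\section{Root numbers attached to isogenies}\label{siso}

Let $f:A\to B$ be an isogeny of principally polarised abelian varieties over a local field, with dual $f^\dagger$. The endomorphism $\phi=f^\dagger f$ is symmetric and semisimple, with totally positive eigenvalues. Its eigenspaces $V_\alpha\subset V_\ell(A)\otimes\bar\Q_\ell$ are therefore symplectic. The traces of elements of the Weil group composed with endomorphisms are rational and independent of $\ell$ \cite{SGA}. As $\epsilon$-factors commute with automorphisms of the coefficient field, the sign $w(V_\alpha)$ depends only on the minimal polynomial of $\alpha$ over $\Q$. For archimedean fields it is $(-1)^{\frac12\dim V_\alpha}$.

\begin{definition}\label{wp}
For each monic irreducible factor $P\in\Z_p[x]$ of the minimal polynomial of $\phi$, choose a root $\alpha_P$ and put $n_P=\ord_pP(0)$. We define
$$w_p(f)=\prod_Pw(V_{\alpha_P})^{n_P}.$$
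\end{definition}

Over a number field $K$ and for odd $p$, \cite[Theorem 4.3]{DD1} gives
\begin{equation}\label{CT}
\sum_vz(f/K_v)\equiv\ord_p\det(\phi\mid\mathcal X_p(A))\pmod2,
\end{equation}
where $\mathcal X_p$ is the dual $p^\infty$-Selmer group tensored with $\Q_p$. The right side is $\sum n_Pr_P$, where $r_P$ is the multiplicity of the eigenvalue $\alpha_P$.

Now let $G$ act on a curve $X$. Write a Brauer relation as a difference $\Theta=S-S'$ of $G$-sets, realised by an injective $G$-map $\Phi:\Z[S]\to\Z[S']$. For $S=\bigsqcup G/H_i$ put $X_S=\bigsqcup X/H_i$, so that $f_\Phi:\Jac_{X_{S'}}\to\Jac_{X_S}$. Let $\tau_\alpha$ be the $\alpha$-eigenspace of $\Phi\Phi^\vee$ on $\mathbb R[S']$, and let $\tau_\Phi=\sum n_P\tau_{\alpha_P}$, with $P$ running over the factors of the minimal polynomial of $\Phi\Phi^\vee$. Then
\begin{equation}\label{tau}
w_p(f_\Phi)=w(X^{\tau_\Phi}),\qquad
\langle\tau_\Phi,\rho\rangle=\ord_p\det\big(\Phi\Phi^\vee\mid\Hom_G(\Z[S'],\rho)\big)
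\end{equation}
for every $\Q[G]$-module $\rho$. By \cite[Corollary 3.21]{DGKM}, the last number has the same parity as the valuation of the regulator constant $\mathcal C_\Theta(\rho)$. So if all representations of $G$ are rational, then $\tau_\Phi\equiv\tau_{\Theta,p}\pmod2$ and $w_p(f_\Phi)=w(X^{\tau_{\Theta,p}})$.

\begin{lemma}\label{cont}
In a family of isogenies, or of curves with a $G$-action, over a smooth $\K$-variety, the following are locally constant on $\K$-points: $z(f)$, $w(V_\alpha)$, $w(X^\tau)$, deficiency, and the Galois action on the fibres of any finite \'etale cover of the base. In particular, to prove an identity between such quantities, one may assume that the objects come from a number field with completion $\K$.
\end{lemma}

\begin{proof}
For Galois actions, and hence root numbers, see \cite[Theorem 5.1]{Ki}. The ratio $\#\coker/\#\ker$ is a quotient of volumes, so it is continuous, and it takes finitely many values. The existence of a point over a given extension is locally constant in a smooth proper family. Only extensions of bounded degree affect the index, which determines deficiency. Finally, any object is a fibre of a family over a smooth variety defined over $\K\cap\bar\Q$, and the points over this field are dense.
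\end{proof}

\section{A local formula for odd primes}\label{sodd}

In this section $p$ is odd and $f:A\to B$ is as in \S\ref{siso}.

\begin{theorem}\label{odd}
Over every local field $\K$ of characteristic $0$,
$$(-1)^{z(f)}=w_p(f)\cdot\det(\ker f)(-1).$$
\end{theorem}

We write $\delta(f/\K)\in\{\pm1\}$ for the ratio of the two sides, and $M=(\ker f)[p^\infty]$.

\subsection{Residue characteristic different from $p$}
This case adapts the method of \cite{CFKS}.

\begin{proposition}\label{away}
If $\K$ is not an extension of $\Q_p$, then $\delta(f/\K)=1$.
\end{proposition}

\begin{proof}
For archimedean $\K$ we have $z(f)=-\ord_p\#M^\Gamma$, $w_p(f)=(-1)^{\ord_p\#M}$ and $\det M(-1)=(-1)^{\ord_p[M:M^\Gamma]}$.

Otherwise let $I$ be the inertia group, $\Fr$ a geometric Frobenius, and $D(\cdot)=\det(-\Fr\mid\cdot)$. Take $\psi$ of level $0$ and the self-dual measure. The constant $\epsilon_0(V)=\epsilon(V)D(V^I)$ is multiplicative in exact sequences and compatible with reduction modulo $p$ \cite[\S\S5--6]{De1}. Let $T_A,T_B$ be the $p$-adic Tate modules. The composition factors of $(T_A/\phi)\otimes W(\bar\F_p)$ are those of a sum of reductions of the $V_\alpha$, in which the roots of $P$ occur $n_P$ times in all. Hence
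$$\epsilon_0(T_A/\phi)=w_p(f)\,D(T_A^I/\phi)\quad\text{in }\bar\F_p.$$
Also $T_A/\phi$ is an extension of $M^*(1)$ by $M$, so the functional equation gives
$$\epsilon_0(T_A/\phi)=\det M(-1)\,D(M^I)\,D(M^*(1)^I).$$

Let $\Pi_A=H^1(I,T_A)_{\rm tors}$, the $p$-part of the component group. There is an exact sequence $0\to T_B^I/fT_A^I\to M^I\to\Pi_A[f]\to0$, and a similar one for $f^\dagger$. Grothendieck's pairing is perfect and symmetric on $\Pi_A$ and on $\Pi_B$ \cite{SGA}, and it makes $\Pi_B[f^\dagger]$ dual to $\Pi_B/f\Pi_A$. Therefore
$$w_p(f)=\det M(-1)\,D(\Pi_A)/D(\Pi_B).$$

For $\Pi=\Pi_A$ or $\Pi_B$, let $\Pi_1$ be the summand on which $\Fr-1$ is nilpotent. Eigenvalues other than $\pm1$ come in inverse pairs, so $D(\Pi)=(-1)^{\ord_p\#\Pi_1}$. The form $\langle x,(\Fr-\Fr^{-1})y\rangle$ is perfect and alternating on $\Pi_1/\Pi^{\Fr}$, so this group has square order. Thus $D(\Pi)=(-1)^{\ord_p\#\Pi^{\Fr}}$. This finishes the proof, since $z(f)=\ord_p(\#\Pi_B^{\Fr}/\#\Pi_A^{\Fr})$.
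\end{proof}

\subsection{Reduction to potentially good reduction}
For the rest of the section $\K/\Q_p$ is finite, and $\K_n$ denotes the $n$th layer of its cyclotomic $\Z_p$-extension.

\begin{lemma}\label{cyc}
If $\K'/\K$ is cyclic of degree $p$, then $\delta(f/\K')=\delta(f/\K)$.
\end{lemma}

\begin{proof}
By Lemma \ref{cont}, we may assume that $f$ is defined over a number field $K$ with $K_v=\K$. By the Grunwald--Wang theorem there is a cyclic extension $K'/K$ of degree $p$ with completion $\K'$ at $v$, in which the other places above $p$ split. By Proposition \ref{away} it suffices to show that the product of $\delta$ over all places is the same for $K$ and $K'$.

We compute this product by \eqref{CT} and reciprocity. The non-trivial characters of $\Gal(K'/K)$ come in pairs $\eta^{\pm1}$, and $w(V_\alpha\otimes\eta)w(V_\alpha\otimes\eta^{-1})=1$. By Poitou--Tate duality, the difference between the Selmer ranks of $V_\alpha\otimes\eta$ and $V_\alpha\otimes\eta^{-1}$ is the total dimension of the tangent spaces above $p$, minus that of the invariants at the infinite places. This does not depend on $\eta$, so it is $0$. Hence the global root number of $V_\alpha$ and the parity of $r_P$ are both unchanged in $K'/K$.
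\end{proof}

\begin{lemma}\label{toric}
It suffices to prove Theorem \ref{odd} when $A$ has potentially good reduction.
\end{lemma}

\begin{proof}
Use the Raynaud uniformisation $A=E/Y$, with $0\to T\to E\to A'\to0$ \cite[Chapters II--III]{FC}. Here $A'$ is principally polarised with potentially good reduction. The lattice $Y$ is identified with the character group of the torus $T$, and $Y\to A'$ classifies the extension. The isogeny $f$ induces maps $f_T$, $f'$, $f_Y$, and $f_T$ acts on characters as $f_Y^\dagger$. We show that $\delta(f/\K)=\delta(f'/\K)$. By Lemma \ref{cyc} we may replace $\K$ by any $\K_n$.

Let $J_1$ be the image of $A'(\K)\to H^1(\K,T)$, and $J_2$ that of $H^1(\K,Y)\to H^1(\K,E)$. The cohomology sequences give
$$z(f)=z(f_T)+z(f')-z(Y^\Gamma)+z(H^1(Y))-z(J_1)-z(J_2).$$
For large $n$ the finite group $H^1(\K_n,Y)$ is independent of $n$, and corestriction from one layer to the next is multiplication by $p$. By duality, $\varinjlim H^1(\K_n,T)$ has no $p$-torsion. So for large $n$ the maps from $H^1(\K_n,Y)[p^\infty]$ to $H^1(\K_n,E)$ and to $H^1(\K_n,A')$ have the same kernel. The second map is dual to $A'(\K_n)\to H^1(\K_n,T)$ \cite[\S2]{HS}. We may thus assume $\ord_p\#J_1=\ord_p\#J_2$, for both $A$ and $B$.

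The Euler characteristic formula for $\ker f_T$ reads
\begin{equation}\label{torus}
z(f_T)-z(H^1(T))+z(H^2(T))=-\ord_p|\deg f_T|_\K.
\end{equation}
By duality, $z(H^1(T))=z(H^1(Y))$ and $z(H^2(T))=-z(f_Y^\dagger\mid Y^\Gamma)$. Therefore
$$z(f)\equiv z(f')+\ord_p\det(\phi\mid Y^\Gamma)+[\K:\Q_p]\ord_p\deg f_T\pmod2.$$
By (W3),
$$w_p(f)=w_p(f')\,(-1)^{\ord_p\det(\phi\mid Y^\Gamma)}\det(Y/\phi)(-1).$$
Finally, $\ker f$ has a filtration with quotients $(\coker f_Y^\dagger)^*(1)$, $\ker f'$ and $\coker f_Y$. So
$$\det(\ker f)(-1)=\det(\ker f')(-1)\,\det(Y/\phi)(-1)\,(-1)^{[\K:\Q_p]\ord_p\deg f_T}.$$
Comparing the last three formulae proves the claim.
\end{proof}

\subsection{Passage to characteristic $p$}
Let $L/\K$ be a finite Galois extension of non-archimedean local fields of any characteristic, with group $\cG$ and different $\m^d$. Suppose that $A$ extends to an abelian scheme $\mathcal A$ over $\O_L$, and put $\fa=\Lie\mathcal A$. Normalise the Haar measure on $\Lie A$ so that an $\O_\K$-lattice $\mathfrak l\subset\fa\cap\Lie A$ has volume $[\fa:\O_L\mathfrak l]^{-1/[L:\K]}$. Let $\vol(A)$ be the resulting volume of $A(\K)$. The next lemma is in the spirit of the congruences of Chai and Yu \cite{CY}.

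\begin{lemma}\label{vol}
The number $\vol(A)$ is determined by $\mathcal A\bmod\m^{3d+1}$ with its action of $\cG$.
\end{lemma}

\begin{proof}
Let $A_m\subset\mathcal A(\O_L)$ be the kernel of reduction modulo $\m^m$, so that $A_m/A_{2m}=\m^m\fa/\m^{2m}\fa$. Choose $b\in\m^{-d}$ of trace $1$. Let $m>d$, and suppose that $x\in\mathcal A(\O_L)$ is invariant modulo $A_{m+d}$. Adding $\sum_\sigma\sigma(b)(\sigma x-x)\in A_m/A_{2m}$ makes it invariant modulo $A_{2m}\subset A_{m+1+d}$. By iteration, $x$ is congruent modulo $A_m$ to an invariant point. The same holds in $\fa$.

Consequently the filtrations $A_m^\cG$ and $(\m^m\fa)^\cG$ have the same successive indices for $m>d$. Their terms have equal volumes for large $m$, and hence for $m=d+1$. For this $m$,
$$\vol(A)=[A(\K):A_m^\cG]\cdot\vol\big((\m^m\fa)^\cG\big).$$
By the lifting property, the first factor is determined modulo $\m^{2d+1}$. If $e_i$ is a basis of $\O_L$ over $\O_\K$ with dual basis $e_i^*$, then $x=\sum e_i\Tr(e_i^*x)$. Hence $\O_L(\m^m\fa)^\cG\supset\m^{m+d}\fa$, and the second factor is determined modulo $\m^{m+2d}$.
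\end{proof}

Return to $\K/\Q_p$, and suppose that $A$ and $B$ have good reduction over $L$, with special fibres $\bar A,\bar B$. By Lemma \ref{cyc} we may assume that $L_n=L\K_n$ is totally ramified of degree $p^n$ over $L$. The theory of the field of norms \cite{Wi} gives a $\cG$-extension $L^\flat/\K^\flat$ in characteristic $p$ with equivariant isomorphisms
$$\O_{L_n}/\m^N\simeq\O_{L^\flat}/\m^N\qquad(N\text{ fixed},\ n\text{ large}).$$
In particular the two differents have the same exponent for large $n$. If $p^n\ge N$, the map $\O_L\to\O_{L_n}/\m^N$ factors through the residue field, so $\mathcal A$ is equivariantly constant modulo $\m^N$.

Let $A^\flat/\K^\flat$ be the descent of the constant abelian variety $\bar A_{L^\flat}$, and define $B^\flat$ and $f^\flat$ likewise. Fix $N$ and $n$ large, and rename $\K_n,L_n$ as $\K,L$. Lemma \ref{vol} gives $\vol(A)=\vol(A^\flat)$ and $\vol(B)=\vol(B^\flat)$. Corresponding representations over sufficiently close local fields have the same $\epsilon$-factors \cite[\S3.7]{De3}, so $w_p(f)=w_p(f^\flat)$.

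Let $k$ be the residue field of $\K$, of order $q=p^r$. Let $\nu$ be the valuation of $\det(\Lie f)$ on the abelian schemes, normalised by $v(\K^\times)=\Z$. As $n$ was large, $\nu\in\Z_{(p)}$. By change of variables,
\begin{equation}\label{zvol}
z(f)=\ord_p\frac{\vol(B)}{\vol(A)}+r\nu.
\end{equation}

For $a\in\Q$, let $\theta^a$ be the $\bar k^\times$-valued character $\sigma\mapsto\sigma(y)/y$ of inertia, where $v(y)=a$. Every $\bar k^\times$-valued character of inertia is $\theta^a$ for a unique $a\in\Z_{(p)}\cap(0,1]$. If $U$ has composition factors $\theta^{a_i}$, normalised in this way, put $s(U)=\sum a_i$.

Write $\K^\flat=k((t))$. By the Katz--Gabber theorem \cite[Theorem 1.4.1]{Ka}, $L^\flat$ is the completion at $0$ of a $\cG$-extension $\mathbb L/k(t)$ that is unramified outside $0,\infty$ and tame at $\infty$. The inertia group $I_\infty$ maps isomorphically onto the tame inertia group at $0$. Descending $\bar A_{\mathbb L}\to\bar B_{\mathbb L}$ gives an isogeny $\mathbb A\to\mathbb B$ over $k(t)$. Its completion at $0$ is $f^\flat$. We write $f_\infty$ for its completion at $\infty$.

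\begin{proposition}\label{ff}
We have
$$(-1)^{z(f)}=w_p(f)\,w_p(f_\infty)\,(-1)^{r(\nu+s(\Lie\bar B)-s(\Lie\bar A))}.$$
\end{proposition}

\begin{proof}
The varieties $\mathbb A,\mathbb B$ become constant over $\mathbb L$. So their Tate--Shafarevich groups are finite \cite{Mi}, and the Birch--Swinnerton-Dyer formula holds for them \cite{KT}. These groups have order a square or twice a square \cite{PS}. The ratio of the regulators is $\det(\phi\mid\mathbb A(k(t))\otimes\Q)$ up to squares. Our local measures are all normalised by one constant differential, so they may be used in the formula. Outside $0,\infty$ the volumes for $\mathbb A$ and $\mathbb B$ agree. Hence
$$\ord_p\frac{\vol_0(\mathbb B)}{\vol_0(\mathbb A)}+\ord_p\frac{\vol_\infty(\mathbb B)}{\vol_\infty(\mathbb A)}\equiv\sum_Pn_Pr_P\pmod{2\Z},$$
where $r_P$ is the multiplicity of $\alpha_P$ in the Mordell--Weil group. By Tate's theorem on homomorphisms over finite fields, $r_P$ is the central order of vanishing of the $L$-function of $V_{\alpha_P}$. The functional equation \cite{De1} then gives $(-1)^{\sum n_Pr_P}=w_p(f^\flat)w_p(f_\infty)$.

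At $\infty$ the ramification is tame, so reduction maps onto the $k$-points of a form of $\bar A^{I_\infty}$. The component group of this form has order prime to $p$. So the $p$-part of its number of points is the same for $A$ and $B$. An eigenvector in $\Lie\bar A$ with character $\theta^a$ becomes invariant when multiplied by $t^{-a}$. So the kernel of reduction has volume $q^{-s(\Lie\bar A)}$. Now use \eqref{zvol}.
\end{proof}

\subsection{Tame characters and proof of Theorem \ref{odd}}
For $n$ a power of $p$, let $U^{(n)}$ be obtained by raising the characters in $U$ to the $n$th power. Put
$$c_n(U)=n\,s(U)-s(U^{(n)})\in\Z.$$
Then $c_{nn'}(U)=n'c_n(U)+c_{n'}(U^{(n)})$. Moreover $c_n(\theta^a)+c_n(\theta^{-a})$ is a multiple of $n-1$. So the parity of $c_n(U)$ depends only on $U+U^*$. We identify tame characters with their Teichm\"uller lifts.

\begin{lemma}\label{tame}
Let $V$ be a semisimple, tame, symplectic representation of the Weil group of a local field with residue field $k$. If its restriction to inertia is $U+U^*$, then $w(V)=(-1)^{c_q(U)}$.
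\end{lemma}

\begin{proof}
If $V=V_1\oplus V_1^*$, take $U$ to be the restriction of $V_1$. Then $U^{(q)}=U$ and $w(V)=\det V_1(-1)=(-1)^{(q-1)s(U)}$.

It remains to treat irreducible $V$. Then $V$ is induced from a character $\eta$ of an unramified extension of degree $2j$. On inertia $\eta=\theta^a$ with $a=b/(q^j+1)$, and the unramified quadratic twist $\eta_0$ of $\eta$ is trivial on the subfield of degree $j$. By \cite[Theorem 3]{FQ} (see also \cite{De2}), $w(\eta_0)$ is the value of $\eta_0$ at a unit of trace zero, which is $(-1)^b$. Hence $w(V)=(-1)^{b-1}$. For $U=\sum_{i<j}\theta^{aq^i}$ we have $c_q(U)\equiv c_{q^j}(\theta^a)=b-1\pmod 2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{odd}]
We may assume that we are in the situation of Proposition \ref{ff}. Let $\O^\flat$ be the tilt of $\O_{\mathbb C_p}$, and let $\mathfrak M_A$ be the contravariant prismatic Dieudonn\'e module of $\mathcal A$ over $\O_{\mathbb C_p}$ \cite{ALB,BS}. It is a free $W(\O^\flat)$-module with a Frobenius $\varphi$, and inertia acts on it semilinearly by functoriality. We use three standard comparisons:
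\begin{itemize}
\item its \'etale realisation is the dual of the Tate module;
\item the cokernel of the linearisation of $\varphi$ is the module of invariant differentials, up to a twist on whose residue line inertia acts trivially;
\item $\mathbb D_A=\mathfrak M_A\otimes W(\bar k)$ is, up to Frobenius twist, the Dieudonn\'e module of $\bar A$.
\end{itemize}
Define $U$ by $U^*=\mathbb D_A/f^*\mathbb D_B$. Comparing the cokernels of $\varphi$ and $f^*$ gives
\begin{equation}\label{lie}
[\Lie\bar B]-[\Lie\bar A]=U^{(p)}-U.
\end{equation}

We claim that $\det M=\theta^{\nu/(p-1)+s(U)}$ on inertia. The claim does not involve polarisations and is multiplicative in $f$, so we may assume $pM=0$. Then $\mathfrak N=\mathfrak M_A/f^*\mathfrak M_B$ embeds in $\mathfrak M_B/p$, so it is free over $\O^\flat$. The cokernel of $\varphi$ on $\mathfrak N$ is that of $f^*$ on differentials. So a generator $x$ of $\det\mathfrak N$ satisfies $\varphi x=yx$ with $v(y)=\nu$. The \'etale realisation $(\det M)^{-1}$ is spanned by $y^{-1/(p-1)}x$, and inertia acts on the reduction of $x$ by $\det U^*$. This proves the claim.

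It follows that $u=\nu+(p-1)s(U)$ is an integer, and that
$$\det M(-1)=(-1)^{u(q-1)/(p-1)}=(-1)^{ru}.$$
By \eqref{lie}, the exponent in Proposition \ref{ff} is $r(u-c_p(U))$. So it remains to prove that $w_p(f_\infty)=(-1)^{rc_p(U)}$.

By duality, $\mathbb D_A/\phi$ has composition factors $U+U^*$. Endomorphisms of $\bar A$ have the same crystalline and $\ell$-adic traces. Hence, on $I_\infty$,
$$U+U^*=\sum_{\alpha\in\bar\Q_p}\ord_p(\alpha)\,V_\alpha.$$
This character is $\Q_p$-valued, so it is stable under $U\mapsto U^{(p)}$. Therefore
$$c_q(U)\equiv\sum_{i<r}c_p(U^{(p^i)})\equiv r\,c_p(U)\pmod2.$$
Group the roots of each $P$ into orbits under the inertia group of $\Q_p$. This shows that $U+U^*$ is the restriction of a sum of the $V_\alpha$ in which the roots of $P$ occur $n_P$ times in all. That sum has root number $w_p(f_\infty)$. Passing from $0$ to $\infty$ inverts $\theta$, which only swaps $U$ and $U^*$. Lemma \ref{tame} now gives $w_p(f_\infty)=(-1)^{c_q(U)}$, as required.
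\end{proof}

\section{Parity of ranks}\label{spar}

At the prime $2$ we need one global input. The descent to $2$-subgroups below follows T.~and V.~Dokchitser's appendix to \cite{DM}. The use of a twisted modular curve of genus $0$ is as in \cite{ST}.

\begin{proposition}\label{parity}
Assume the Shafarevich--Tate conjecture. Then $(-1)^{\rk A}=w(A)$ for every principally polarised abelian variety $A$ over a number field $K$.
\end{proposition}

\begin{proof}
By Theorem \ref{odd}, \eqref{CT} and reciprocity, for every isogeny $f$ and odd $p$ we have
\begin{equation}\label{glob}
(-1)^{\sum n_Pr_P}=\prod_vw_p(f/K_v).
\end{equation}
Let $G=\Gal(K(A[3])/K)\subset{\rm GSp}_{2g}(\F_3)$. We induct on $|G|$, with $K$ allowed to vary.

Suppose first that $G$ is a $2$-group. The stabiliser of a decomposition of $\F_3^{2g}$ into orthogonal planes has order $2\cdot24^gg!$, and so has odd index. Thus $A[3]$ is an orthogonal sum $\bigoplus\Ind_{F_i/K}W_i$ with $\dim W_i=2$. The twist of $X(3)$ classifying isomorphisms $E[3]\simeq W_i$ that invert the pairing is $\PP^1$, because it has genus $0$ and its Hodge bundle has degree $1$. Choose such elliptic curves $E_i/F_i$, and let $A'$ be the product of their Weil restrictions. The quotient of $A\times A'$ by the graph of $A[3]\simeq A'[3]$ is principally polarised, and the quotient map has $f^\dagger f=3$. By \eqref{glob}, parity holds for $A\times A'$. It holds for $A'$ by \cite[Theorem 1.2]{DD2}, and hence for $A$.

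In general, for an orthogonal representation $\tau$ of a subgroup of $G$, let $\delta(\tau)$ be the global root number of the twist of $A$ by $\tau$, multiplied by $(-1)^{\langle\tau,A(K(A[3]))\otimes\mathbb C\rangle}$. This function is multiplicative, invariant under induction and under Galois conjugation, and trivial on $\sigma\oplus\sigma^*$. By the inductive hypothesis, $\delta(\Ind_H^G1)=1$ for $H\ne G$. Solomon's induction theorem therefore reduces us to quasi-elementary $G$.

If such a $G$ is not a $2$-group, it has a quotient $C_p\rtimes C_{2^k}$ with $p$ odd and faithful action. If $k=0$, the regular representation of $C_p$ is $1+\sigma+\sigma^*$ and we are done. If $k\geq1$, the quotient contains $D_{2p}$. The standard Brauer relation of $D_{2p}$ gives an isogeny between products of Weil restrictions of $A$. Applying \eqref{glob} to it, and computing as in \eqref{tau} with \cite[Example 3.14]{DGKM}, we get $\delta(1+\epsilon+\rho)=1$ for the sign character $\epsilon$ and any irreducible $\rho$ of dimension $2$. Since $1+\epsilon$ is induced from $C_p$, we have $\delta(\rho)=1$. The permutation representation of $C_p\rtimes C_{2^k}$ on $p$ points is $1$ plus a sum of representations $\Ind\rho$. Hence $\delta(1)=1$.
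\end{proof}

\section{Local invariants at the prime 2}\label{stwo}

From now until \S\ref{scomp} we take $p=2$. By a $G$-cover $X\to C$ we mean a curve $X$ on which $G$ acts freely outside finitely many geometric points, with $C=X/G$.

\subsection{The correction term}
In $D_8$ let $s_a,s_b$ be non-conjugate reflections and $Z$ the centre. Let $V_a=\langle s_a,Z\rangle$ and $V_b=\langle s_b,Z\rangle$, and let $\epsilon_a,\epsilon_b$ be the characters with these kernels. Let $\sigma$ be the irreducible representation of dimension $2$.

\begin{definition}\label{rho}
We consider the following relations $\Theta$, with $\tau=\tau_{\Theta,2}$:
$$\begin{array}{lll}
G=C_2\times C_2:&\Theta_4=C_2^a+C_2^b+C_2^c-2G-\{1\},&\tau=\Q[G];\\
G=D_8:&\Theta_8=\langle s_a\rangle-V_a-\langle s_b\rangle+V_b,&\tau=\epsilon_a+\epsilon_b+\sigma.
\end{array}$$
Let $X\to C$ be a $G$-cover over a field $L$ of characteristic $0$. Let $x$ be a branch point, with residue field $F_x$ and inertia group $I$. The Galois group of $F_x$ acts on the fibre above $x$ through $N_G(I)/I$. If this quotient has order $2$, call the resulting character $\eta_x$. If $I=Z$, regard $\epsilon_a,\epsilon_b$ as Galois characters. Define $\rho_x$ by
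$$\begin{array}{c||c|c|c|c|c}
G&C_2\times C_2&D_8&D_8&D_8&D_8\\\hline
I&C_2&\langle s_a\rangle&\langle s_b\rangle&Z&C_4\\\hline
\rho_x&1-\eta_x&\chi_2(1-\eta_x)&\eta_x-1&\epsilon_a-1-\chi_2(\epsilon_b-1)&\chi_2-1
\end{array}$$
and put $R(X)=\sum_x\Ind_{F_x/L}\rho_x$. Let $H^0(X^\tau)=\Hom_G(\tau,H^0(X_{\bar L},\Q))$. Writing $\Theta=\sum n_HH$, let
$$e(X)=\sum_Hn_H\sum_Y\ord_2\deg Y,$$
where $Y$ runs over the geometric components of $X/H$, and $\deg Y$ is the degree of $Y$ over its image in $C_{\bar L}$. Finally, set
$$\rho_\Theta(X)=R(X)+2H^0(X^\tau)+e(X)\chi_{-1}.$$
\end{definition}

Fix $\Phi$ realising $\Theta$. Let $d=d(X)=\ord_2\deg f_\Phi$, and let $c\in\{0,1\}$ be its parity. By \eqref{tau}, $2d=\dim H^1(X^{\tau_\Phi})$, so $c$ does not depend on $\Phi$.

\begin{theorem}\label{two}
Assume the Shafarevich--Tate conjecture. For $G,\Theta,\tau$ as above and every $G$-cover $X$ over a local field $\K$ of characteristic $0$,
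$$(-1)^{\ord_2\Lambda_\Theta(X/\K)}=w(X^\tau/\K)\cdot w(\rho_\Theta(X)+c\chi_{-1}).$$
The last factor equals $\sw_2(\rho_\Theta(X)+c\chi_{-1})$.
\end{theorem}

We will prove the identity for every $\psi$. Only its last factor can depend on $\psi$, so that representation must have trivial determinant. The second assertion then follows from (W2).

Put $\ii=w(\chi_{-1})$ and $\iota=\ord_2|2|_\K$, so that $\ii^2=(-1,-1)=(-1)^\iota$. By \cite[Theorem 5.17]{DGKM}, $\Lambda_\Theta$ is independent of $\Phi$, and
\begin{equation}\label{Lam}
\Lambda_\Theta(X/\K)=\frac{\#\coker f_\Phi(\K)}{\#\ker f_\Phi(\K)}\cdot\frac{\mu(X_S)}{\mu(X_{S'})}\cdot\Big|\sqrt{\deg f_\Phi\cdot\mathcal C^{\rm sf}}\Big|_\K.
\end{equation}
Here $\mathcal C^{\rm sf}$ is the square-free part of $\deg f_\Phi$, and $\mu$ has a factor $2$ for each connected component that is deficient over its field of constants. Let $\lambda$ be the $2$-adic valuation of the first two factors, and put
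$$\Xi(X)=(-1)^\lambda\ii^{d}=(-1)^{\ord_2\Lambda_\Theta}\ii^{-c},\qquad
\Omega(X)=\Xi(X)\,w(X^\tau)\,\det H^0(X^\tau)(-1)\,\ii^{-e(X)}.$$
Theorem \ref{two} asserts that $\delta(X):=\Omega(X)/w(R(X))$ equals $1$.

\subsection{Picard groups}
The direct image of $\O^\times_{X_S}$ on $C$ is obtained from that of $\O_X^\times$ by applying $\Hom_G(\Z[S],\cdot)$. So $\Phi$ induces maps on units and Picard groups, and on $\Pic^0$ it induces $f_\Phi$. All values of $z$ below refer to these maps. Put
\begin{gather*}
\eu(X)=z(\Pic)-z(H^0(\O^\times)),\qquad h^0=\dim H^0(X^{\tau_\Phi}),\\
w^+(X)=w(X^\tau)\,\det H^0(X^\tau)(-1)\,(-1)^{\dim H^0(X^\tau)^\Gamma}.
\end{gather*}

\begin{lemma}\label{pic}
We have $\Omega(X)=(-1)^{\eu(X)}\,w^+(X)\,\ii^{d-h^0}$ and $e(X)\equiv h^0\pmod2$.
\end{lemma}

\begin{proof}
Let $Y$ be a geometrically connected curve over a local field. By \cite{Li} (see also \cite[\S8]{PS}), the index of $\Pic^0(Y)$ in the rational points of $\Jac_Y$ is the period of $Y$, and the index of $Y$ is $\mu(Y)$ times its period. Both facts also hold over $\mathbb R$ and $\mathbb C$. Let $N(Y)=\Z[\pi_0(Y_{\bar\K})]^\Gamma$, the target of the degree map. It follows that
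$$\lambda\equiv z(\Pic)+z(N)\pmod2.$$

The group $H^0(Y,\O^\times)$ consists of the points of a torus with characters $\Z[\pi_0(Y_{\bar\K})]$ and trivial $H^1$. The map $\Phi$ induces an isogeny of such tori, which acts on characters through $\Phi^\vee$. Let $d_0$ be the valuation of its degree. As in \eqref{torus},
$$z(H^0(\O^\times))=z(\Phi^\vee\mid N)-\iota d_0.$$
This is also clear over $\mathbb C$. Over $\mathbb R$, the numbers of real and of complex components agree for $X_S$ and $X_{S'}$. Let $d_0^\pm$ be the valuations of the determinants on the $\pm1$ eigenlattices of cocharacters. Then $d_0=d_0^++d_0^-$, $z(H^0(\O^\times))=-d_0^-$ and $z(\Phi^\vee\mid N)=d_0^+$, so the formula holds again.

By \eqref{tau}, $z(N)+z(\Phi^\vee\mid N)=\dim H^0(X^{\tau_\Phi})^\Gamma$. Hence
$$\lambda\equiv\eu(X)+\dim H^0(X^\tau)^\Gamma-\iota d_0\pmod 2.$$
Finally, $\Phi$ and $\Phi^\vee$ act as adjoint maps on cocharacters, for the diagonal form with entries $\deg Y$. Taking determinants gives $h^0=2d_0+e(X)$. Both assertions follow.
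\end{proof}

\begin{lemma}\label{res}
If $F/\K$ is finite and $X$ is a $G$-cover over $F$, then $\delta(X)$ is unchanged when $X$ is viewed as a curve over $\K$. (Over $F$ we use $\psi\circ\Tr$.)
\end{lemma}

\begin{proof}
Both $\lambda$ and $w(R(X))$ are unchanged, while $d$ and $e$ are multiplied by $[F:\K]$. Let $\kappa=\det(\Ind_{F/\K}1)(-1)$. By (W1) and (W2), $\ii_\K^{[F:\K]}=\kappa\,\ii_F$. So $\Omega$ is multiplied by $\kappa^{d-e}\kappa^{d}\kappa^{h^0}=1$.
\end{proof}

\subsection{Smoothing nodes}

\begin{definition}
Let $X,X'$ be $G$-covers of a connected curve $C$. Suppose given finitely many closed points $x$, and disjoint closed analytic discs $|\xi|\le r$ around them, where the coordinate $\xi$ is defined over $F_x$ and $r\in|\bar\K^\times|$. Let $U$ be the complement of the corresponding open discs. We call $X'$ a \emph{smoothing} of $X$ if
\begin{enumerate}
\item $X$ and $X'$ are isomorphic $G$-covers over $U$, and
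\item over each disc, the geometric components of $X$ and $X'$ have the respective forms
\begin{equation}\label{cheb}
u^m=\xi\qquad\text{and}\qquad u^m+v^m=\xi-a,\quad uv=t\quad(t\neq0).
\end{equation}
\end{enumerate}
The smoothing is \emph{small} if $|a|/r$ and $|t|^m/r^2$ lie below the bound required in the next proof. This bound depends only on $\K$ and $\Phi$, and it is $1$ in odd residue characteristic.
\end{definition}

Here $m\in\{1,2,4\}$. The second cover in \eqref{cheb} is the dihedral cover of degree $2m$ of the line, ramified to orders $2,2,m$ at $a\pm2t^{m/2}$ and $\infty$. The coordinates are determined by $\xi$ up to roots of unity and order, so $G\times\Gamma$ permutes them up to roots of unity. The same equations therefore define genus $0$ covers $Q,Q'$ of $\bigsqcup_x\PP^1_{F_x}$ with group $G$. They agree with $X,X'$ over the discs, and for a small smoothing, $Q'$ is a smoothing of $Q$.

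The following has the shape of the double point relation of \cite{LP}.

\begin{proposition}\label{surgery}
If $X'$ is a small smoothing of $X$, then $\delta(X')/\delta(X)=\delta(Q')/\delta(Q)$.
\end{proposition}

\begin{proof}
By Lemma \ref{pic}, it suffices to show that the changes in $R$, $d-h^0$, $w^+$ and $\eu$ depend only on the covers of the discs. For $R$ this is clear. For $d-h^0$ it follows from the equivariant Riemann--Hurwitz formula.

Suppose that $\K$ is archimedean. Then $w^+=(-1)^{d-h^0}$. Consider the direct images of $\O^\times$ on the space $C(\mathbb C)/\Gamma$. By the exponential sequence they have no cohomology above degree $1$, and the cone of $\Phi$ on them is constructible with finite stalks. The number $\eu(X)$ is the Euler characteristic of this cone. It is therefore a sum of contributions from $U$ and from the open discs.

Now let $\K$ be non-archimedean. Choose a $G\times\Gamma$-stable semistable vertex set of $X$ that lies over $U$ and contains the boundary points of the discs. It is also a semistable vertex set of $X'$. So the two semistable reductions have the same components, and the graph of $X'$ has one extra edge for each annulus in \eqref{cheb}. By (W3), $w^+$ is the product of a root number from the components and that of $\Hom_G(\tau,H^1-H^0)\otimes Sp(2)$, where $H^i$ is the cohomology of the graph. As $H^1-H^0$ is the class of the edges minus that of the vertices, $w^+(X')/w^+(X)$ depends only on the new edges.

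It remains to treat $\eu$. Let $\mathcal D\subset X$ and $\mathcal A\subset X'$ be the preimages of the closed discs. Let $X_U$ be the common preimage of $U$, and let $\partial=X_U\cap\mathcal D=X_U\cap\mathcal A$. Let $\mathcal P$ be the group of units on $\mathcal D$ that equal $1$ at the centres. The canonical factorisation of units on discs and annuli gives $G$-isomorphisms
$$\O(\mathcal D)^\times=\mathcal M\times\mathcal P,\qquad\O(\mathcal A)^\times=\mathcal M'\times\mathcal P.$$
Here $\mathcal M$ consists of the locally constant units and $\mathcal M'$ of the monomials. A pair of series $P_1,P_2$ on the two discs that an annulus replaces corresponds to $P_1(u)P_2(v)$. We normalise the roots of unity in the coordinates so that their ratios on $\partial$ are close to $1$, which makes this correspondence equivariant.

The quotients of $\mathcal D$ and $\partial$ by subgroups of $G$ are unions of discs and circles over finite extensions of $\K$, so they have trivial Picard groups. The Picard groups of the quotients of the affinoids $X_U$ and $\mathcal A$ are finite. The Mayer--Vietoris sequences give
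\begin{align*}
\eu(X)&=\eu(b)+z(\Pic X_U)-z(\mathcal M),\\
\eu(X')&=\eu(b')+z(\Pic X_U)-z(\mathcal M')+z(\Pic\mathcal A).
\end{align*}
Here $b,b':\O(X_U)^\times\times\mathcal P\to\O(\partial)^\times$ are the two restriction maps, and $\eu(b)$ is the Euler characteristic of the cone of $\Phi$ on the two-term complex defined by $b$.

We claim that $\eu(b)=\eu(b')$. Tensor with $\Z_{(2)}$ and write the groups additively. Choose a power $n$ of $2$ such that $\Psi=n\Phi^{-1}$ is $2$-integral. For a small smoothing, the values of $b'-b$ are functions close enough to $1$ that the binomial series for the $n$th root converges. So $b'=b+n\eta$ for a $G$-homomorphism $\eta$. The cone for $b$ is a three-term complex with maps
$$y\mapsto(by,\Phi y),\qquad(y_1,y_2)\mapsto\Phi y_1-by_2.$$
The automorphism $(y_1,y_2)\mapsto(y_1+\eta\Psi y_2,y_2)$ of its middle term turns it into the cone for $b'$. This proves the claim. So $\eu(X')-\eu(X)$ depends only on $\mathcal D$ and $\mathcal A$.
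\end{proof}

\section{Covers in a linear system}\label{slin}

We now prove Theorem \ref{two}. By multiplicativity and Lemma \ref{res}, we may assume that $C$ is geometrically connected.

\subsection{Collisions}
A $C_2\times C_2$-cover is obtained by adjoining $\sqrt g$ and $\sqrt h$, for functions $g,h$ on $C$. In this case put $C_*=C$. For a $D_8$-cover, put $C_*=X/V_a=C(\sqrt g)$. Then $X/\langle s_a\rangle=C_*(\sqrt h)$ for a function $h$ on $C_*$, and $X=C_*(\sqrt h,\sqrt{\bar h})$ with $\bar h$ the conjugate of $h$. Also $X/V_b=C(\sqrt{h\bar h})$.

We keep $g$ fixed and write $X_h$ for the cover. It makes sense for any section $h$ of the square of a line bundle on $C_*$ that vanishes on no component. For a geometric point $x$ of $C$, let $n(x)$ be the number of zeros of $h$ above $x$, counted with multiplicity, plus $1$ if $\sqrt g$ ramifies at $x$. We call $x$ a \emph{collision} if $n(x)=2$. The possibilities, labelled by the order $m$ of inertia, are:
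\begin{itemize}
\item $m=1$: a double zero of $h$;
\item $m=2$: a simple zero at a branch point of $\sqrt g$ (for $C_2\times C_2$), or two conjugate simple zeros (for $D_8$);
\item $m=4$: a simple zero at a ramification point of $C_*\to C$ (for $D_8$).
\end{itemize}
Suppose that a collision is separated into two points $\xi_1\neq\xi_2$ of a disc on which the relevant units are geometrically squares. The cover is then generated geometrically by
$$\sqrt{(\xi-\xi_1)(\xi-\xi_2)};\qquad\sqrt{\xi-\xi_1},\ \sqrt{\xi-\xi_2};\qquad\sqrt{\sqrt{\xi-\xi_1}\pm\sqrt{\xi_2-\xi_1}}$$
in the three cases. These are the dihedral covers in \eqref{cheb}.

\begin{lemma}\label{zero}
A small smoothing that separates collisions does not change $\delta$.
\end{lemma}

\begin{proof}
By Proposition \ref{surgery} and Lemma \ref{res}, it suffices to prove $\delta(Q)=\delta(Q')=1$ for a single rational point $x$. In genus $0$ we have $d=0$ and $w(X^\tau)=1$, and $\Xi$ is the product of the Brauer classes of the conics occurring in $\Theta$. Also $e=0$ whenever the geometric components have cyclic stabilisers, as $\Theta$ restricts to zero on cyclic subgroups.

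\emph{The cover $Q$.} No component of a quotient is deficient, because it is totally ramified above $\xi=0$. Also $R(Q)=2\rho_x$ and $H^0(Q^\tau)=\tau^I$. So we need $\det\rho_x(-1)=\det\tau^I(-1)$, with $\rho_x=0$ if $m=1$. For $m=1$ we have $\det\tau=1$. For $m=2$ both determinants are $\eta_x$, or both are $\epsilon_a\epsilon_b$. For $m=4$ we have $\tau^I=0$ and $(2,-1)=1$.

For $Q'$, the ramification determines $g$ and $h$ up to constants and squares. We make an affine change of $\xi$ in each case.

\emph{Case $m=1$.} For $C_2\times C_2$, take $g=B$ and $h=A(\xi^2-D)$. A conic base changed to the algebra $\K(\sqrt B)$ contributes trivially. So $\Xi=(A,D)(AB,D)=(B,D)$. Since $H^0(Q'^\tau)=1+\chi_B$, we get $\Omega=(B,-D)$. This is the root number of $R=(1+\chi_D)(1-\chi_B)$.

For $D_8$, the curve $C_*$ is a pair of lines and $h=(A(\xi^2-D),B)$. The same conics and the same $H^0(Q'^\tau)$ occur. The representation $R$ is twisted by $\chi_2$, which has no effect because $\det R=1$.

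\emph{Case $m=2$, $G=C_2\times C_2$.} Take $g=B(1+\xi)/2$ and $h=A(1-\xi)/2$. Then $Q'$ is the conic with class $(A,B)$, its proper quotients have rational points, and $e=1$. So $\Omega=(A,B)\ii^{-1}$. By (W2) this is the root number of $R=3-\chi_A-\chi_B-\chi_{-AB}$.

\emph{Case $m=2$, $G=D_8$.} Take $g=D$ and $h=\beta(1-\xi/\sqrt D)/2$, with $\beta$ a unit of the algebra $F=\K(\sqrt D)$. The quotients by $\langle s_a\rangle$ and $V_a$ are lines over $F$. The quotient by $V_b$ has class $(N\beta,D)=1$. The quotient by $\langle s_b\rangle$ is $\Tr(y^2/\beta)=1$, and its class $\kappa$ is the Hasse--Witt invariant of $\Tr(\beta y^2)$. As $H^0(Q'^\tau)=\chi_D$ and $e=1$, we get $\Omega=\kappa\,(D,-1)\,\ii^{-1}$. With $B=D\cdot N\beta$,
$$R=\chi_2(1+\chi_D-\Ind\chi_\beta)+\chi_D-1-\chi_2(\chi_{-B}-1).$$
Removing the two twists by $\chi_2$ changes the root number by $(2,DB)(2,-B)=(2,D)$. By (W4), $w(\Ind\chi_\beta)=(2,D)\,\kappa\,w(\chi_B)$. Since $w(\chi_B)w(\chi_{-B})=\ii$, we obtain $w(R)=\Omega$.

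\emph{Case $m=4$.} Take $g=\xi$ and $h=A(1+\sqrt\xi)$. All four quotients are totally ramified above $\infty$, so they have rational points. Also $\tau^G=0$ and $e=0$, so $\Omega=1$. The branch points $1,0,\infty$ give
$$R=\chi_2(1-\chi_{2A})+(\chi_A-1)+(\chi_2-1)=2\chi_2-2,$$
whose root number is $(2,-1)=1$.
\end{proof}

\begin{lemma}\label{easy}
We have $\delta(X)=1$ in each of the following cases:
\begin{enumerate}
\item $X=X_h$ with $h$ a square;
\item the residue characteristic is odd, $\psi$ has level $0$, and $X\to C$ extends to a $G$-cover of smooth proper curves over $\O_\K$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), $X$ is induced from the double cover $C(\sqrt g)$ and a subgroup $I$ of order $2$, which is $\langle s_b\rangle$ for $D_8$. The restriction of $\Theta$ to $I$ is zero, so $\Xi=1$ and $e=0$. The restriction of $\tau$ is twice a rational representation, so $\Omega=1$. Each $\eta_x$ is trivial, so $R=0$.

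In (2), $z(f_\Phi)=0$ and no curve is deficient. All the representations involved are unramified, so their root numbers are $1$.
\end{proof}

\subsection{Proof of Theorem \ref{two}}
By Lemma \ref{cont} we may assume that $X$ is defined over a number field $K$, with $K_{v_0}=\K$. Choose a global additive character whose component at $v_0$ is $\psi$, up to scaling by a square. Write $\delta_v$ for $\delta$ computed over $K_v$. For every $G$-cover $X'$ over $K$,
\begin{equation}\label{prod}
\prod_v\delta_v(X')=1.
\end{equation}
Indeed, the signs $(-1)^\lambda$ multiply to $(-1)^{\langle\tau,\Jac_{X'}(K)\otimes\Q\rangle}$ by \cite[Theorem 5.8]{DGKM}. As $\tau$ is a virtual permutation representation, Proposition \ref{parity} shows that this is the global root number of $X'^\tau$. The remaining factors multiply to $1$ by (W2).

\emph{Step 1: the linear system.} Write $X=X_{h}$, where $h$ is a section with simple zeros of the square of a line bundle. Multiply $h$ by the square of a general section of a sufficiently ample bundle. We obtain a line bundle $\mathcal L$ of large degree on each component of $C_*$, and a section
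$$h_0\in\V:=H^0(C_*,\mathcal L^2)$$
with $X_{h_0}=X$ and $n(x)\le2$ for all $x$. Let $h_1\in\V$ be the square of a general section of $\mathcal L$.

View $\V$ as an affine space over $K$. Let $\V^\circ$ be the open set where $n(x)\le1$ for all $x$. Let $\mathbb W$ be the closed set where $\sum_x\max(n(x)-1,0)\ge2$, including the sections that vanish on a component. A member of $\mathbb W$ vanishes on a subscheme of some length $l\le4$ that moves in a family of dimension at most $l-2$. Since $\mathcal L$ has large degree, $\mathbb W$ has codimension at least $2$.

\emph{Step 2: almost all places.} Choose a finite set $\Sigma$ of places containing $v_0$ and the places above $2$ and $\infty$. Enlarge it so that, outside $\Sigma$, the additive character has level $0$, the objects $C$, $C(\sqrt g)$, $\mathcal L$, $\V$ have good reduction, and $\V^\circ$ has a point over the residue field. Let $v\notin\Sigma$, and let $h\in\V^\circ(K_v)$ be integral with reduction outside $\mathbb W$. We claim that $\delta_v(X_h)=1$.

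If the reduction has no collision, this is Lemma \ref{easy}(2). Otherwise it has exactly one, which lies at a rational point. Over the residue disc $|\xi|<1$ of that point, $X_h$ has the second form in \eqref{cheb}, with $|a|,|t|<1$. Take $r<1$ close to $1$. Over $|\xi|\le r$, replace $X_h$ by the cover of the first form in \eqref{cheb} that has the same boundary. By rigid GAGA this gives a $G$-cover of $C$ of which $X_h$ is a small smoothing. Its branch divisor is \'etale over $\O_v$, and it is unramified along the special fibre. So it has good reduction by Abhyankar's lemma. The claim follows from Lemmas \ref{zero} and \ref{easy}(2).

\emph{Step 3: constancy.} For each $v\in\Sigma$, choose a value taken by $h\mapsto\delta_v(X_h)$ on $\V^\circ(K_v)$. The set where it is taken is open by Lemma \ref{cont}, and stable under scaling by squares. As $\mathbb W$ has codimension at least $2$, Ekedahl's sieve (\cite{Ek}; see also \cite[\S9]{PS}) gives an $h\in\V(K)$ that lies in all these sets and has integral reduction outside $\mathbb W$ at every $v\notin\Sigma$. By \eqref{prod} and Step 2, the chosen values multiply to $1$. Varying only the choice at $v_0$, we see that $\delta_{v_0}(X_h)$ is constant on $\V^\circ(\K)$.

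\emph{Step 4: degeneration.} For $i=0,1$, let $Z_i$ be the part of the divisor of $h_i$ that lies above collisions. It has large degree on each component of $C_*$. Take a general function $\varphi_i$ with polar divisor $Z_i$, and consider $h_i(1+\varepsilon\varphi_i)\in\V(\K)$ for small $\varepsilon\ne0$.

Outside fixed small discs around the collisions, $1+\varepsilon\varphi_i$ is a square. Inside each disc, Weierstrass preparation shows that the collision separates into two points, which tend to the centre as $\varepsilon\to0$. They are distinct because $\varphi_i$ is general. So the section lies in $\V^\circ(\K)$, and it defines a small smoothing of $X_{h_i}$. By Lemma \ref{zero}, Step 3 and Lemma \ref{easy}(1),
$$\delta(X)=\delta(X_{h_0})=\delta(X_{h_1})=1.\qquad\qed$$

\section{Comparison of local constants}\label{scomp}

Call a Brauer relation \emph{dihedral} if it has the form $\Theta=\sum k_i\Theta^{(i)}$, where each $\Theta^{(i)}$ is $\Theta_4$ or $\Theta_8$ in a subquotient $G_i/N_i$.

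All relations of $C_2\times C_2$ and $D_8$ are dihedral. For $D_8$, a relation is determined by the coefficients of $V_a,V_b,G$. Evaluating characters at the rotations shows that the last coefficient, and the sum of the first two, are even. Such triples are spanned by those of $\Theta_8$ and of $\Theta_4$ in $V_a$ and in $G/Z$.

The constant $w_{\rm arith}$ depends on lists of pairs $(\Theta,p)$ in the symmetric groups \cite[Notation 7.6]{DGKM}. We take any lists in which the relations with $p=2$ are dihedral. By the previous paragraph, those constructed in \cite[proof of Theorem 7.3]{DGKM} have this property.

\begin{definition}
Let $X$ be a $G$-cover over a field $L$ of characteristic $0$, with $G=S_n$ or $C_2\times C_2$, and let $\Theta$ be realised by a fixed $\Phi$. Put $d=\ord_p\deg f_\Phi$. For odd $p$, let $\mathfrak b(X,\Theta,p)\in\Br(L)[2]$ be the class of the cyclic algebra
$$\big(\det(\ker f_\Phi)\cdot\omega_p^{\lceil d/2\rceil},\,-1\big),$$
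where $\omega_p$ is the mod $p$ cyclotomic character. For $p=2$ and dihedral $\Theta$, let $c\in\{0,1\}$ be the parity of $d$, and put
$$\mathfrak b(X,\Theta,2)=\sw_2\Big(c\chi_{-1}+\sum_ik_i\,\rho_{\Theta^{(i)}}(X/N_i)\Big).$$
By \cite[Definition 7.7]{DGKM}, $w_{\rm arith}(Y/\K)$ is the product of $(-1)^{\ord_p\Lambda_\Theta(X/\K)}$ over a finite list of triples $(X,\Theta,p)$. This list is constructed from $Y\to\PP^1$ compatibly with base change. We let $\mathfrak b(Y)$ be the product of the classes $\mathfrak b(X,\Theta,p)$ over the same list.
\end{definition}

\begin{theorem}\label{main}
Assume the Shafarevich--Tate conjecture. For every cover $Y\to\PP^1$ over a local field $\K$ of characteristic $0$,
$$w_{\rm arith}(Y/\K)=w(Y/\K)\cdot\mathfrak b(Y/\K).$$
\end{theorem}

\begin{proof}
We claim that each triple satisfies
$$(-1)^{\ord_p\Lambda_\Theta(X/\K)}=w(X^{\tau_{\Theta,p}})\,\mathfrak b(X,\Theta,p).$$
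For odd $p$ this follows from Theorem \ref{odd}, \eqref{tau} and \eqref{Lam}, since $\omega_p(-1)=(-1)^{\ord_p|p|_\K}$. For $p=2$, the quantity $\Xi$ is independent of $\Phi$. So it is multiplicative in $\Theta$, and compatible with lifting and inducing relations. The same is true of $w(X^{\tau_{\Theta,2}})$ by \eqref{tau}. The claim therefore follows from Theorem \ref{two}.

It remains to multiply the root numbers. We use the curves $\Delta_Y$, $\Delta^1_Y$, $\Delta^2_Y$ and the four factors of \cite[Definitions 7.5 and 7.7]{DGKM}, and put $Y_1=\Delta_Y^1$. For $S_n$, the sum of the $\tau_{\Theta,p}$ is the standard representation plus the sign character, up to trivial summands and doubles. So the factors $\alpha(Y)$ and $\alpha(Y_1)$ contribute $w(Y)w(\Delta_Y)$ and $w(Y_1)w(\Delta_{Y_1})$. The factor $\beta(Y)$ contributes $w(\Delta^2_Y)=w(\Delta_Y)w(Y_1)$, and $\gamma(Y_1)$ contributes $w(\Delta_{Y_1})$. The product of all four is $w(Y)$.
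\end{proof}

\begin{proof}[Proof of Corollary \ref{hyp}]
Let $n=\deg h$. Apply Theorem \ref{two} to the cover $X=\PP^1(\sqrt x,\sqrt h)$, choosing $\Phi$ so that $f_\Phi=f^\dagger$. All the curves have rational points. We have $d=n-1$, $e=1$, $H^0(X^\tau)=1$ and
$$R(X)=\Ind_{F/\K}(1-\chi_\theta)+1-\chi_{h(0)}.$$
Since $f^\dagger f=2$, we have $z(f)+z(f^\dagger)\equiv(n-1)\iota\pmod 2$. The theorem thus gives
$$(-1)^{z(f)}\,w(J_1)w(J_2)=w(R(X))\,\ii^n.$$
By (W4) and the identity $w(\chi_a)w(\chi_{-a})=\ii$, the right side is $w(\chi_{h(0)})^{-1}\prod_iw(\chi_{a_i})$. The form has determinant $h(0)$ modulo squares, so by (W2) this equals $\prod_{i<j}(a_i,a_j)$.
\end{proof}

\begin{remark}
We have not proved an unconditional formula for all Brauer relations at all primes. For odd $p$, Theorem \ref{odd} does cover every relation. For $p=2$ there are two restrictions. First, the Shafarevich--Tate conjecture is used, though only to prove \eqref{prod}. Second, relations that are not dihedral in the above sense, such as the primitive relation of $D_{16}$, are not treated. They are not needed for $w_{\rm arith}$.
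\end{remark}

\end{document}
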